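\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{defin}{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\VA{{\rm VA}}\def\KVA{{\rm KVA}}
\def\U{\mathcal U}\def\LL{\mathcal L}\def\Lk{{\rm Lk}}\def\id{{\rm id}}
\def\Sal{{\rm Sal}}\def\Fix{{\rm Fix}}\def\re{{\rm Re}\,}

\title{CAT(0) developments of Artin groups and virtual Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the mirrored complexes over which the development of an Artin group is CAT(0). This happens exactly when the development of the Coxeter group is CAT(0), and it can be tested on two mirrors at a time. It follows that the virtual Deligne complex of every virtual Artin group is CAT(0). We also prove that every virtual Artin group has a cocompact classifying space for proper actions whose dimension is its virtual cohomological dimension. The last two results were conjectured by Gavazzi and Martin.
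\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

A \emph{Coxeter graph} $\Gamma$ with vertex set $S$ encodes a symmetric matrix $(m_{s,t})_{s,t\in S}$ whose entries are $1$ on the diagonal and lie in $\{2,3,\dots,\infty\}$ elsewhere. Unless otherwise stated, $S$ is finite. Write $\Pi(a,b,m)$ for the word $aba\cdots$ with $m$ letters. The \emph{Artin group} $A[\Gamma]$ has generators $\sigma_s$, $s\in S$, and a relation $\Pi(\sigma_s,\sigma_t,m_{s,t})=\Pi(\sigma_t,\sigma_s,m_{s,t})$ whenever $2\le m_{s,t}<\infty$. Making the generators involutions gives the \emph{Coxeter group} $W[\Gamma]$, in which the image of $\sigma_s$ is denoted by $s$. The following group was introduced by Bellingeri, Paris and Thiel \cite{BPT23} as a generalization of the virtual braid group.

\begin{defin}
The \emph{virtual Artin group} $\VA[\Gamma]$ is generated by elements $\sigma_s$ satisfying the relations of $A[\Gamma]$ and elements $\tau_s$ satisfying those of $W[\Gamma]$, subject to
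\[
\sigma_s\,\Pi(\tau_t,\tau_s,m_{s,t}-1)=\Pi(\tau_t,\tau_s,m_{s,t}-1)\,\sigma_r\qquad(2\le m_{s,t}<\infty),
\]
where $r=s$ for even $m_{s,t}$ and $r=t$ for odd $m_{s,t}$.
\end{defin}

If $G$ is one of these three groups and $X\subseteq S$, then $G_X$ denotes the \emph{standard parabolic subgroup} generated by the generators indexed by $X$. It is the group of the same kind attached to the full subgraph $\Gamma_X$, and $G_X\cap G_Y=G_{X\cap Y}$. This is due to Van der Lek \cite{vLek83} for Artin groups, and to G\'alvez Mateos, Gavazzi and Paris \cite{GGP26} for virtual Artin groups. We call $X$ \emph{spherical} if $W[\Gamma_X]$ is finite.

A recurring strategy is to reduce a question about $G$ to its parabolic subgroups. Each label $\infty$ provides an action on a tree, and this is how the word problem is treated in \cite{GGP26}. In the absence of such labels one would like an action on a CAT(0) complex instead. The candidates come from the following construction.

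\begin{defin}
A \emph{mirrored complex} for $\Gamma$ is a connected, locally finite, piecewise Euclidean complex $Z$ with finitely many isometry types of cells, together with nonempty subcomplexes $Z_s$, $s\in S$, called \emph{mirrors}. Set $S(z)=\{s\in S\mid z\in Z_s\}$. Here $S$ may be infinite, provided that $|S(z)|$ is bounded and that the $m_{s,t}$ take finitely many values. The \emph{development} of $G$ over $Z$ is the piecewise Euclidean complex
\[
\U(G,Z)=(G\times Z)/\sim\,,\qquad (g,z)\sim(h,z)\ \Leftrightarrow\ g^{-1}h\in G_{S(z)}\,.
\]
\end{defin}

Let $P,Q$ be closed convex subsets of a CAT(0) space, and let $0<\theta\le\pi/2$. We write $\angle(P,Q)\ge\theta$ if $P\cap Q\ne\emptyset$, if
\begin{equation}\label{angle}
d(y,Q)\ge\sin\theta\cdot d(y,P\cap Q)\quad\text{for all }y\in P\,,
\end{equation}
and if the same holds with $P$ and $Q$ exchanged. Our main result is the following.

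\begin{thm}\label{main}
Let $\Gamma$ be a Coxeter graph and let $Z$ be a mirrored complex for $\Gamma$. The following are equivalent.
\begin{itemize}
\item[(1)] $\U(A[\Gamma],Z)$ is CAT(0).
\item[(2)] $\U(W[\Gamma],Z)$ is CAT(0).
\item[(3)] $Z$ is CAT(0), its mirrors are convex, and $\angle(Z_s,Z_t)\ge\pi/m_{s,t}$ whenever $2\le m_{s,t}<\infty$.
\end{itemize}
\end{thm}

The mirrors may have any codimension, they may cut through $Z$ or overlap, and the sets $S(z)$ need not be spherical. The application to virtual Artin groups depends on this freedom.

Let $K$ be the Davis chamber of $\Gamma$ with the Moussong metric (see Subsection \ref{sub22}). The developments of $W[\Gamma]$, $A[\Gamma]$ and $\VA[\Gamma]$ over $K$ are the \emph{Davis complex}, the \emph{Deligne complex} and the \emph{virtual Deligne complex}. The last one was introduced in \cite{GM26} and \cite{GP26}. G\'alvez Mateos and Paris \cite{GP26} show that its cubical metric is CAT(0) exactly when $\Gamma$ is of FC type. Gavazzi and Martin \cite{GM26} conjecture the next two statements, and prove them for locally reducible graphs.

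\begin{thm}\label{virt}
For every Coxeter graph $\Gamma$, the virtual Deligne complex $\U(\VA[\Gamma],K)$ is CAT(0).
\end{thm}

\begin{thm}\label{class}
Let $d$ be the largest cardinality of a spherical subset of $S$. Then $\VA[\Gamma]$ has a cocompact classifying space for proper actions of dimension $d$. It is virtually torsion free, of virtual cohomological dimension $d$.
\end{thm}

\begin{rem}
The Davis complex is CAT(0) by Moussong's theorem \cite{Mou88}. So the case $Z=K$ of Theorem \ref{main} is the conjecture of Charney and Davis \cite{CD95} that the Deligne complex is CAT(0). Cases of it are proved in \cite{CD95} (dimension two), \cite{Cha00} (locally reducible graphs), \cite{Cha04} (type $A_3$) and \cite{GH25} (type $B_3$). Allcock \cite{All13} reduced it to a conjecture on branched covers of $\C^n$, studied further by Panov and Petrunin \cite{PP16,PP26}. We need the spherical case as a first step, and we prove it in Section \ref{sec3}. We do not use the recent proof of the $K(\pi,1)$ conjecture \cite{OAI26}.
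\end{rem}

Theorem \ref{main} also applies to the \emph{relative Artin complex} of $X\subseteq S$ defined by Huang \cite{Hua24}. Its vertices are the left cosets of the subgroups $A[\Gamma]_{S\setminus\{x\}}$, $x\in X$, and cosets with a common element span a simplex.

\begin{corl}
If $\Gamma_X$ is connected and of affine type, then the relative Artin complex of $X$, built from copies of the Euclidean Coxeter simplex of $\Gamma_X$, is CAT(0).
\end{corl}

\begin{proof}
This complex is $\U(A[\Gamma],Z)$, where $Z$ is the simplex, the $Z_x$ for $x\in X$ are its facets, and $Z_s=Z$ for $s\notin X$. Condition (3) holds for pairs in $X$ because $\U(W[\Gamma_X],Z)$ is a Euclidean space. It is trivial for the other pairs.
\end{proof}

Section \ref{sec2} collects background material. In Section \ref{sec3} we treat spherical Deligne complexes, by shrinking a sphere through the metrics of Couwenberg, Heckman and Looijenga. In Section \ref{sec4} we establish a relative version of Moussong's lemma and prove Theorem \ref{main}. Theorems \ref{virt} and \ref{class} are proved in Section \ref{sec5}.

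\section{Preliminaries}\label{sec2}

We use freely the following facts from \cite[Chapters I.7 and II.1--II.5]{BH99}. A polyhedral complex with finitely many isometry types of cells is complete, and it has the local upper curvature bound of its cells if and only if its vertex links are CAT(1). The links of all its cells are then CAT(1). A complete, simply connected, locally CAT(0) length space is CAT(0). A space is CAT(1) if and only if its Euclidean cone is CAT(0), and the corresponding local statement holds away from the apex. Spherical joins of CAT(1) spaces are CAT(1).

CAT(1) spaces may be empty or disconnected. A subset of such a space is called \emph{convex} if it contains every geodesic of length $<\pi$ between two of its points.

\subsection{Short loops}

A loop is \emph{short} if its length is $<2\pi$. It is \emph{shrinkable} if it is null-homotopic through loops whose lengths are bounded by a constant $<2\pi$. For compact spaces the following lemma goes back to Bowditch \cite{Bow95}. Some of our spaces are not locally compact, so we give a proof.

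\begin{lem}\label{loops}
Let $M$ be a complete, locally CAT(1) length space.
\begin{itemize}
\item[(1)] A shrinkable loop of length $\ell$ is null-homotopic through loops of length $\le\ell$.
\item[(2)] Given a compact set and $\ell<2\pi$, there is $\varepsilon>0$ with the following property. If two loops of length $\le\ell$ are uniformly $\varepsilon$-close and one of them lies in the compact set, then both or neither are shrinkable.
\item[(3)] $M$ is CAT(1) if and only if every short loop is shrinkable.
\end{itemize}
\end{lem}

\begin{proof}
Let $\mathcal G$ be the space of constant speed local geodesics $[0,1]\to M$ of length $<\pi$. Each of them is the image of a geodesic of some CAT(1) space under a local isometry defined on a neighborhood of that geodesic (patchwork along a geodesic, \cite[Chapter 9]{AKP24}). So the endpoint map $\mathcal G\to M\times M$ is a local homeomorphism, length is locally $1$-Lipschitz in each endpoint, and the local inverses are uniformly Lipschitz while lengths stay away from $\pi$. By completeness, a rectifiable path in $M\times M$ can be lifted as long as lengths stay away from $\pi$.

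Call a short loop $\gamma$ \emph{spanned} if $r\mapsto(\gamma(0),\gamma(r))$ has a lift $c_r$ with $c_0$ and $c_1$ constant. Then $c_r$ is no longer than either of $\gamma|_{[0,r]}$ and $\gamma|_{[r,1]}$. Hence the loops $\gamma|_{[0,r]}\cdot c_r^{-1}$ contract $\gamma$ and are no longer than $\gamma$.

Suppose that $\gamma$ is spanned, of length $\le\ell$, and that $\gamma'$ is $\varepsilon$-close to it. Take $2\varepsilon<\pi-\ell/2$, with $\varepsilon$ so small that balls of radius $2\varepsilon$ near $\gamma$ are CAT(1). Moving the endpoints of the $c_r$ along short geodesics shows that $\gamma'$ is spanned. By subdividing a null-homotopy we see that shrinkable loops are spanned. This proves (1) and (2).

In a CAT(1) space, short loops are spanned by geodesics. Conversely, suppose that all short loops are spanned, and let $c,c'\in\mathcal G$ have the same endpoints. The lift spanning $c\cdot c'^{-1}$ begins with the initial segments of $c$ and ends with those of $c'$, so $c=c'$. Lifting a path of length $<\pi$ produces an element of $\mathcal G$ that is no longer than the path. Thus points at distance $<\pi$ are joined by unique geodesics, which vary continuously. Alexandrov's patchwork \cite[II.4.9]{BH99} now shows that $M$ is CAT(1).
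\end{proof}

\subsection{The Davis chamber}\label{sub22}

References for this subsection are \cite{CD95} and \cite[Chapter 12 and Appendix I]{Dav08}. Let $X$ be spherical. Take a Euclidean space with a basis $(\alpha_s)_{s\in X}$ such that $\langle\alpha_s,\alpha_t\rangle=-\cos(\pi/m_{s,t})$, and define $v_\emptyset$ by $\langle v_\emptyset,\alpha_s\rangle=1$ for all $s\in X$. The \emph{block}
\[
B_X=\Big\{x\in v_\emptyset-\sum_{s\in X}\R_{\ge0}\,\alpha_s\ \Big|\ \langle x,\alpha_s\rangle\ge0\text{ for all }s\in X\Big\}
\]
is a combinatorial cube. Its vertices are the projections $v_Y$ of $v_\emptyset$ onto $\bigcap_{s\in Y}\alpha_s^\perp$, for $Y\subseteq X$, and $B_Y$ is a face of $B_X$. The \emph{Davis chamber} $K$ is the union of the blocks. Its mirror $K_s$ is the union of the faces $B_X\cap\alpha_s^\perp$ with $s\in X$.

The $\alpha_s$, $s\in X$, span a spherical simplex $\lambda_X$, and these simplices form the \emph{nerve} of $\Gamma$. The unit vectors $x$ with all $\langle x,\alpha_s\rangle\ge0$ form the \emph{Coxeter simplex} of $X$. The development of $A[\Gamma_X]$ over the Coxeter simplex is the \emph{spherical Deligne complex} $\Delta_X$. The link of $v_Y$ in $B_X$ is the spherical join of the Coxeter simplex of $Y$ and $\Lk(\lambda_Y,\lambda_X)$.

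A piecewise spherical simplicial complex is a \emph{metric flag complex} if its edges have length $\ge\pi/2$, and if pairwise adjacent vertices span a simplex whenever the matrix of cosines of their edge lengths is positive definite. The nerve is an example. The property passes to links and to full subcomplexes.

\subsection{Virtual Artin groups}

Let $\Phi$ be the root system of $W[\Gamma]$, and let $r_\beta$ be the reflection in $\beta\in\Phi$. Define a Coxeter graph $\hat\Gamma$ on $\Phi$ by setting $\hat m_{\beta,\gamma}=m_{s,t}$ if $(\beta,\gamma)=(w\alpha_s,w\alpha_t)$ for some $w,s,t$, and $\hat m_{\beta,\gamma}=\infty$ otherwise. Identify $W[\Gamma]$ with the subgroup generated by the $\tau_s$. Let $\KVA[\Gamma]$ be the normal closure of the $\sigma_s$.

\begin{thm}[Bellingeri--Paris--Thiel \cite{BPT23}]\label{BPT}
The element $\delta_\beta=w\sigma_sw^{-1}$ depends only on $\beta=w\alpha_s$. The $\delta_\beta$ are the standard generators for an identification $\KVA[\Gamma]=A[\hat\Gamma]$, and $\VA[\Gamma]=A[\hat\Gamma]\rtimes W[\Gamma]$.
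\end{thm}

In particular, $\VA[\Gamma]_X=A[\hat\Gamma]_{\Phi_X}\rtimes W[\Gamma]_X$, where $\Phi_X$ is the root system of $\Gamma_X$.

\section{Spherical Deligne complexes}\label{sec3}

\begin{thm}\label{sph}
The complex $\Delta_X$ is CAT(1) for every spherical $X$.
\end{thm}

Since $\Delta_X$ is the join of the complexes of the components of $\Gamma_X$, we may assume that $W=W[\Gamma_X]$ is irreducible.

\subsection{Dunkl metrics}

Let $V=\C^n$ be the complexified reflection representation of $W$, and let $V^\circ$ be the complement of its $N$ reflection hyperplanes. For such a hyperplane $H=\ker\alpha_H$, let $\pi_H$ be the orthogonal projection onto $H^\perp$. By Schur's lemma, $\sum_H\pi_H=(N/n)\,\id$. For a tangent vector $\xi$ at $z\in V^\circ$ and for $\mu\in[0,1]$, set
\[
C_\xi=\frac nN\sum_H\frac{\alpha_H(\xi)}{\alpha_H(z)}\,\pi_H\,,\qquad\nabla^\mu=d-\mu C\,,\qquad\kappa=\frac{\mu n}N\,.
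\]
If $e$ is the Euler vector field, then $C_\xi e=C_e\xi=\xi$, so $\nabla^\mu e=(1-\mu)\,\id$. Our Hermitian forms are linear in the first variable.

\begin{thm}[Couwenberg--Heckman--Looijenga {\cite[Sections 2 and 3]{CHL05}}]\label{CHL}
Let $n\ge2$. The connection $\nabla^\mu$ is flat and torsion free. There are $W$-invariant, $\nabla^\mu$-parallel Hermitian forms $g_\mu$ on the tangent bundle of $V^\circ$, depending smoothly on $\mu\in[0,1]$, such that $g_0$ is the standard form, $g_\mu$ is positive definite for $\mu<1$, and $g_1$ is positive semidefinite with kernel $\C e$.
\end{thm}

For $n=1$ we take $g_\mu=|z|^{-2\mu}|dz|^2$. For $\mu<1$ set $w=e/(1-\mu)$ and $\varphi_\mu=g_\mu(w,w)$. Since $\nabla^\mu w=\id$, the field $w$ is the position vector in suitable flat charts. The coefficients of $g_\mu$ are multiplied by $|c|^{-2\mu}$ under $z\mapsto cz$, and $\varphi_\mu$ is multiplied by $|c|^{2-2\mu}$. So $(V^\circ,g_\mu)$ is the Riemannian cone over $M_\mu^\circ=\{\varphi_\mu=1\}$. Let $M_\mu$ be the metric completion of $M^\circ_\mu$, and let $\tilde M_\mu$ be the metric completion of the universal cover of $M_\mu^\circ$.

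\begin{prop}\label{cover}
The space $\tilde M_\mu$ is CAT(1) for every $\mu\in[0,1)$.
\end{prop}

The case $\mu=0$ implies Theorem \ref{sph}, as shown by Allcock \cite[proof of Theorem 7.3]{All13}. Indeed, the cone over $\Delta_X$ is the preimage of $\R^n$ in the cone over $\tilde M_0$, and the lifts of $x+iy\mapsto x+ity$ converge, as $t\to0$, to a $1$-Lipschitz retraction onto it.

If $n=1$, then $M_\mu$ is a circle of length $2\pi(1-\mu)$ and $\tilde M_\mu=\R$. From now on $n\ge2$. We argue by induction, assuming that the results of this section hold in smaller rank.

Let $x\in V\setminus\{0\}$. Write $V=V_0\oplus V_1\oplus\dots\oplus V_k$, where $V_0$ is the fixed space of the stabilizer of $x$, and $V_1,\dots,V_k$ carry the irreducible factors of that stabilizer. The operator $R=\kappa\sum_{H\ni x}\pi_H$ vanishes on $V_0$ and is a scalar $\mu_j$ on $V_j$. If $\mu>0$, then $0<\mu_j<\mu$, since equality would make $V_j$ invariant under $W$. So, for every $\mu\in[0,1]$,
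\begin{equation}\label{nonres}
l-R\ \text{ and }\ l-{\rm ad}\,R\ \text{ are invertible for all integers }l\ge1\,.
\end{equation}
Let $g^j$ and $\varphi^j$ be the form and the function attached to $V_j$ with parameter $\mu_j$. The next lemma is a version with parameters of the local decomposition in \cite{CHL05,dBP21}.

\begin{lem}\label{chart}
There are holomorphic coordinates $(y_0,\dots,y_k)\in\bigoplus V_j$ centered at $x$, depending smoothly on $\mu\in[0,1]$ and preserving each hyperplane through $x$, in which
\begin{gather*}
g_\mu=Q_\mu\oplus c_1g^1\oplus\dots\oplus c_kg^k\,,\\
g_\mu(e,e)=Q_\mu\big(x+(1-\mu)y_0\big)+(1-\mu)^2\sum_jc_j\varphi^j(y_j)\,.
\end{gather*}
Here $Q_\mu$ is a constant Hermitian form on $V_0$, and the $c_j$ depend only on $\mu$.
\end{lem}

\begin{proof}
Put $y=z-x$, and let $e'$ be the Euler field in $y$. Write $\nabla^\mu=\nabla'-\Omega$, where $\nabla'=d-\Omega'$ retains only the hyperplanes through $x$. Then $\nabla'$ is the product of the connections of the $V_j$, the form $\Omega$ is holomorphic, and $\Omega'(e')=R$.

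By \eqref{nonres}, the Fuchsian equation $e'P=[R,P]+\Omega(e')P$ has a holomorphic solution with $P(0)=\id$. The form $\Psi=dP-[\Omega',P]-\Omega P$ vanishes on $e'$, so flatness gives $L_{e'}\Psi=[R,\Psi]+\Omega(e')\Psi$. Its homogeneous terms have weights $\ge1$, hence $\Psi=0$ by \eqref{nonres}. Thus $\nabla^\mu P=P\nabla'$.

The form $\omega=(\id-R)P^{-1}dy$ is $\nabla'$-closed, because $\nabla^\mu$ is torsion free. The function $f(y)=\int_0^1t^{-R}\omega_{ty}(y)\,dt$ satisfies $(e'-R)f=\omega(e')$. By Cartan's formula, $(L_{e'}-R)(\nabla'f-\omega)=0$, so $\nabla'f=\omega$. Therefore the vector field $Pf=y+O(|y|^2)$ has the parallel and holomorphic covariant derivative $P(\id-R)P^{-1}$. It follows that its flow $F_t$ preserves $\nabla^\mu$ and the hyperplanes. Poincar\'e's linearizing map $\lim_{t\to\infty}\exp(t)F_{-t}$ preserves the hyperplanes and carries $\nabla^\mu$ to its scaling limit $\nabla'$. This map provides the coordinates. All these constructions are smooth in $\mu$.

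Let $g'$ be the sum of the standard form on $V_0$ and the $g^j$. Then $g_\mu=g'(T\cdot,\cdot)$ with $T$ parallel. The $g'$-norm of $T$ is constant, so $T=O(|\alpha_H|^{-\kappa})$ near a generic point of $H$. As $\kappa<1$, the theorems of Riemann and Hartogs extend $T$ holomorphically. The equation $dT=[\Omega',T]$ shows that $T(0)$ commutes with each $\pi_H$, and then \eqref{nonres} gives $T=T(0)$. The first formula follows from Schur's lemma. Finally, $e$ and $x+(1-\mu)\big(y_0+\sum_jy_j/(1-\mu_j)\big)$ have the same covariant derivative and the same value at $y=0$. They are equal by \eqref{nonres}, which gives the second formula.
\end{proof}

\begin{corl}\label{local}
Let $\mu\in[0,1)$.
\begin{itemize}
\item[(1)] The function $\varphi_\mu(z)$ extends continuously to $[0,1)\times V$, and $M_\mu$ is the compact set $\{\varphi_\mu=1\}\subset V$. Its distance $d_\mu(x,x')$ is jointly continuous in $(\mu,x,x')$.
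\item[(2)] If $\mu>0$, a shortest path between two points of $M_\mu^\circ$ lies in $M_\mu^\circ$.
\item[(3)] $\tilde M_\mu$ is locally CAT(1).
\end{itemize}
\end{corl}

\begin{proof}
By Lemma \ref{chart} and induction, $\varphi_\mu$ is continuous and positive near each $x\ne0$, and the assertions on the metric in (1) hold locally. They hold globally because shortest paths can be cut into boundedly many pieces lying in such charts.

Suppose that a path as in (2) leaves $M^\circ_\mu$ for the first time at $x$. The cone over it contains a geodesic through $x$, whose component in $V_1$ is a nonconstant geodesic passing through the apex. So the link of that apex contains two points at distance $\ge\pi$. This contradicts Lemma \ref{flow} below in smaller rank.

For a small ball $B$ around $x$, the group $\pi_1(B\cap V^\circ)$ injects into $\pi_1(V^\circ)$, since it maps isomorphically to $\pi_1(V\setminus\bigcup_{H\ni x}H)$. So, near a point above $x$, the cone over $\tilde M_\mu$ is isometric to an open subset of the product of $V_0$ with the cones over the spaces $\tilde M_{\mu_j}$ of the $V_j$. This product is CAT(0) by induction, which proves (3).
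\end{proof}

\subsection{An inequality}

\begin{prop}\label{ineq}
For every $\mu\in[0,1)$ and every tangent vector $\xi$ of $V^\circ$,
\[
|g_\mu(C_\xi\xi,e)|\le g_\mu(\xi,\xi)\,.
\]
\end{prop}

\begin{proof}
By continuity we may assume that $\mu>0$, and that the line $t\mapsto z+t\xi$ meets the hyperplanes at $N$ distinct points $t_H\in\C$. Restrict $g=g_\mu$, $\nabla=\nabla^\mu$ and $\varphi=\varphi_\mu$ to this line. Then
\[
u:=\partial\bar\partial\varphi=g(\xi,\xi)\,,\qquad\partial^2\varphi=g(\nabla_\xi\xi,w)=-\frac\mu{1-\mu}\,g(C_\xi\xi,e)\,.
\]
So it suffices to prove that, for every $0<a<1-\mu$,
\begin{equation}\label{goal}
|\partial^2\varphi|\le\frac{1-a}a\,u\,.
\end{equation}

Near $t_H$ the connection is holomorphically equivalent to $d-\kappa\pi_H\,dt/(t-t_H)$. Hence $g=|t-t_H|^{-2\kappa}|f_1|^2+|f_2|^2+\dots+|f_n|^2$ for a holomorphic coframe $(f_j)$, and $\nabla w=\id$ forces $f_1(w)$ to vanish at $t_H$. In particular $g$ is bounded below, and $\varphi$ is the sum of a smooth function and $|t-t_H|^{2-2\kappa}$ times a smooth function. At infinity, $|t|^{2\mu}g$ and $|t|^{2\mu-2}\varphi$ are smooth and positive in the variable $1/t$. Put $\rho(t)=\min_H|t-t_H|$. Since $\kappa\le\mu$, the derivatives of $\varphi$ of order $j=2,3,4$ are $O(\rho^{2-2\mu-j})$ on $\C$. Those of order two agree with the distributional derivatives.

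\emph{Step 1.} Define
\[
\LL_\varepsilon u(t_0)=\int_{|t-t_0|>\varepsilon}\frac{u(t_0)-u(t)}{|t-t_0|^{2+2a}}\,d{\rm Area}(t)\,.
\]
We show that $\LL_\varepsilon u(t_0)\ge0$ when $\varepsilon<\rho(t_0)$. The argument is the usual Hodge-theoretic computation of the sign of an intersection form. Translate so that $t_0=0$. On the trivial bundle $V$ over $\C\setminus\{0,t_H\}$, use the metric $|t|^{-2a}g$ and its flat connection $D=\nabla-a\,dt/t$. For a square integrable form $\omega=\omega'dt+\omega''d\bar t$, put $I(\omega)=\|\omega'\|^2-\|\omega''\|^2$.

A square integrable holomorphic section extends over the punctures, because the metric is bounded below there. The extension is zero, because the metric is comparable to $|t|^{-2(a+\mu)}$ at infinity and $a+\mu<1$. By Weyl's lemma, the sections $D_tf$, for $f$ smooth with compact support, are therefore dense in $L^2$. If $D\omega=0$, Stokes' theorem gives $I(\omega)=I(\omega-Df)\le\|\omega'-D_tf\|^2$. Hence $I(\omega)\le0$.

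On $|t|<\rho(0)$, write $\xi=\sum_{l\ge0}\xi_lt^l$ in a $\nabla$-parallel $g$-orthonormal frame. Put $f=\sum_l\xi_lt^l/(l-a)$, so that $Df=\xi\,dt/t$. Let $\chi$ be smooth, equal to $0$ near $0$ and to $1$ for $|t|\ge\varepsilon/2$. The form $\omega$ equal to $D(\chi f)$ for $|t|\le\varepsilon$ and to $\xi\,dt/t$ elsewhere is closed and square integrable. Stokes' theorem on the disc $|t|\le\varepsilon$ gives
\[
0\ge I(\omega)=\int_{|t|>\varepsilon}\frac{u(t)}{|t|^{2+2a}}\,d{\rm Area}+\pi\sum_{l\ge0}\frac{|\xi_l|^2\,\varepsilon^{2l-2a}}{l-a}\,.
\]
The term $l=0$ equals $-u(0)\int_{|t|>\varepsilon}|t|^{-2-2a}$, and the other terms are nonnegative. This proves the claim.

\emph{Step 2.} Use Taylor's formula on $|t-t_0|<\rho(t_0)/2$ and the bound $u=O(\rho^{-2\mu})$ elsewhere. This gives $\LL_\varepsilon u=O(\rho^{-2\mu-2a})$ uniformly in $\varepsilon$, and this bound is locally integrable. So $\nu=\lim_{\varepsilon\to0}\LL_\varepsilon u$ is nonnegative, and $\int\nu\zeta=\int u\,\LL\zeta$ for every Schwartz function $\zeta$. Here $\LL=\lim\LL_\varepsilon$ is a positive multiple of $(-\partial\bar\partial)^a$.

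Let $p(t)=|t|^{2a}$. The Riesz kernel $\partial\bar\partial p=a^2|t|^{2a-2}$ inverts $\LL$ up to a factor $c>0$. Let $\mathcal D$ be $\partial\bar\partial$ or $\partial^2$. If the Fourier transform of the Schwartz function $\zeta$ vanishes near $0$, then
\[
\int(\mathcal Dp*\nu)\,\zeta=\int\varphi\;\partial\bar\partial\LL(\mathcal Dp*\zeta)=c\int\varphi\,\mathcal D\zeta=c\int(\mathcal D\varphi)\,\zeta\,.
\]
Thus $\mathcal Dp*\nu-c\,\mathcal D\varphi$ is a polynomial. Both terms are $O(\rho^{-2\mu})$, so this polynomial is zero. Since $\nu\ge0$ and $|\partial^2p|=\frac{1-a}a\,\partial\bar\partial p$, we obtain \eqref{goal}.
\end{proof}

\subsection{Shrinking the sphere}

\begin{lem}\label{flow}
There are diffeomorphisms $\Theta_\mu:M_0^\circ\to M_\mu^\circ$ such that the Riemannian metrics $h_\mu=\Theta_\mu^*g_\mu$ satisfy
\begin{equation}\label{lip}
\Big(\frac{1-\mu'}{1-\mu}\Big)^2h_\mu\le h_{\mu'}\le h_\mu\qquad(0\le\mu\le\mu'<1)\,.
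\end{equation}
If $\mu>0$, any two points of $M_\mu$ are at distance $<\pi$.
\end{lem}

\begin{proof}
Define a self-adjoint operator $G$ by $\partial_\mu g=g(G\cdot,\cdot)$. In matrix form we have $g^{-1}\partial g=-\mu C$. Differentiating in $\mu$ gives $\nabla^{1,0}G=-C$, hence $\nabla_\xi G=-C_\xi-C_\xi^*$. Consider the $\mu$-dependent vector field
\[
v=-\frac12Gw-\frac w{1-\mu}\,,\qquad\text{for which}\qquad\nabla_\xi v=-\frac12G\xi+\frac12C_\xi^*w-\frac\xi{2(1-\mu)}\,.
\]
We have $\partial_\mu\varphi=g(Gw,w)+2\varphi/(1-\mu)=-2\,\re g(v,w)$. So $\varphi_\mu$ is constant along the trajectories of $v$, with $\mu$ as time. Moreover,
\begin{equation}\label{deriv}
(\partial_\mu g+L_vg)(\xi,\xi)=g(G\xi,\xi)+2\,\re g(\nabla_\xi v,\xi)=\frac{\re g(C_\xi\xi,e)-g(\xi,\xi)}{1-\mu}\,.
\end{equation}
By Proposition \ref{ineq}, the flow satisfies \eqref{lip} wherever it is defined. It commutes with $W$ and with scalars of modulus one.

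We show that the flow is complete. Let $x(\mu)\in M_\mu^\circ$ be a trajectory, let $r$ be a reflection, and put $f(\mu)=d_\mu(x(\mu),r\,x(\mu))$. By Corollary \ref{local}, $f$ is continuous, and for $\mu>0$ it is realized by a path in $M_\mu^\circ$. This path can be transported by the flow for a short time in either direction. It follows that $f$ is nonincreasing and that $f(\mu)/(1-\mu)$ is nondecreasing. So the trajectory cannot approach a hyperplane while $\mu$ stays in a compact subset of $[0,1)$. The flow therefore defines the diffeomorphisms $\Theta_\mu$.

The map $\Theta_\mu$ extends to a $1$-Lipschitz map from the round sphere $M_0$ onto $M_\mu$. The images of two antipodal points are joined by half an orbit of the unit scalars, which has length $\pi(1-\mu)$. This proves the last assertion.
\end{proof}

\begin{lem}\label{collapse}
As $\mu\to1$, the metrics $h_\mu$ tend to $0$ almost everywhere.
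\end{lem}

\begin{proof}
In Lemma \ref{chart}, the form $Q_1$ is semidefinite and $Q_1(x)=0$, so $Q_\mu(x,\cdot)=O(1-\mu)$. By compactness and connectedness of the Euclidean unit sphere, there is a constant $c\ge0$ such that
\begin{equation}\label{expand}
g_\mu(e,e)=c\,(1-\mu)+O((1-\mu)^2)
\end{equation}
uniformly on that sphere. Suppose that $c=0$. Then $\varphi_\mu$ converges smoothly on $V^\circ$ to a bounded function, homogeneous of degree $0$, with Levi form $g_1$. This function is subharmonic on generic complex lines outside finitely many points, hence constant. So $g_1=0$, contrary to Theorem \ref{CHL}. Thus $c>0$.

Let $b_\mu(z)\in[0,1]$ be the supremum of $|g_\mu(C_\xi\xi,e)|$ over the $g_\mu$-unit vectors $\xi\in e^\perp$ at $z$. It is invariant under scaling of $z$. Locally uniformly on $V^\circ$ we have $g_\mu(\cdot,e)=O(1-\mu)$. By \eqref{expand}, the hyperplane $e^\perp$ stays uniformly transverse to $\C e=\ker g_1$, so its unit vectors stay bounded. Hence $b_\mu\to0$ locally uniformly.

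Let $m_\mu$ be the Riemannian measure of $M_\mu^\circ$, normalized to have mass $1$. Taking the trace of the connection form shows that $\det g_\mu$ is proportional to $\prod_H|\alpha_H|^{-2\kappa}$. So the radial projection of $m_\mu$ to the Euclidean unit sphere has density proportional to $\varphi_\mu^{-n}\prod_H|\alpha_H|^{-2\kappa}$. The function $\prod_H|\alpha_H|^{-2n/N}$ is integrable on that sphere. Indeed, near $x$ it is comparable to the volume density of $\bigoplus g^j$ for $\mu=1$, and the links of these cones have finite volume by Lemma \ref{flow} in smaller rank. By \eqref{expand}, the densities of the $m_\mu$ have a common integrable bound near $\mu=1$. Therefore $\int b_\mu\,dm_\mu\to0$.

A tangent vector of $M_\mu^\circ$ has the form $\xi=ire+\eta$, with $r\in\R$ and $\eta\perp e$, and
\[
g(C_\xi\xi,e)=-r^2g(e,e)+g(C_\eta\eta,e)\,.
\]
The real part of the last term is a traceless quadratic form in $\eta$. So \eqref{deriv} has constant trace on $M_\mu^\circ$, and $\Theta_\mu$ carries $m_0$ to $m_\mu$. We also get
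\[
\partial_\mu h_\mu\le-\frac{1-b_\mu\circ\Theta_\mu}{1-\mu}\,h_\mu\,.
\]
Put $J=\int_0^1(1-b_\mu\circ\Theta_\mu)\,d\mu/(1-\mu)$. Since $\int b_\mu\,dm_\mu\to0$, the integral of $J$ over any set of positive measure is infinite. Hence $J=\infty$ almost everywhere, and $h_\mu\to0$ wherever $J=\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cover}]
Use the maps $\Theta_\mu$ to view the $\tilde M_\mu$ as a single space carrying a family of metrics that satisfy \eqref{lip}. Fix $\mu_0$, and let $\gamma$ be a short loop in $\tilde M_{\mu_0}$. By Corollary \ref{local} and Lemma \ref{loops}\,(3), it suffices to show that $\gamma$ is shrinkable. By Lemma \ref{loops}\,(2), we may assume that $\gamma$ is an $h_0$-geodesic polygon in the universal cover of $M_0^\circ$, and we may perturb its vertices.

Fill $\gamma$ by a triangulated disc, mapped so that the triangles are small $h_0$-geodesic triangles of perimeter $<1$. By Fubini's theorem and Lemma \ref{collapse}, after a generic perturbation of the vertices, $h_\mu\to0$ at almost every point of every edge. As $h_\mu\le h_0$, the total $h_\mu$-length of the edges tends to $0$. Sweeping across the triangles one at a time, we see that $\gamma$ is shrinkable in $\tilde M_{\mu'}$ for some $\mu'\in(\mu_0,1)$.

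Let $\ell<2\pi$ be the $h_{\mu_0}$-length of $\gamma$. By Lemma \ref{loops}\,(1), $\gamma$ is null-homotopic through loops of $h_{\mu'}$-length $\le\ell$. By \eqref{lip}, it is then shrinkable in $\tilde M_\mu$ whenever $\mu_0\le\mu\le\mu'$ and $(1-\mu)/(1-\mu')<2\pi/\ell$. Repeating this finitely many times, we reach $\mu=\mu_0$.
\end{proof}

\section{Developments}\label{sec4}

We begin with three lemmas on angles. The distance to the empty set is taken to be infinite.

\begin{lem}\label{locangle}
Let $P,Q$ be intersecting convex subcomplexes of a piecewise Euclidean CAT(0) complex. Then \eqref{angle} holds if and only if the following holds at each $z\in P\cap Q$: every point of $\Lk(z,P)$ at distance $\ge\pi/2$ from $\Lk(z,P\cap Q)$ is at distance $\ge\theta$ from $\Lk(z,Q)$. For a given $y\in P$, the inequality follows from this condition at the projection of $y$ onto $P\cap Q$.
\end{lem}

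\begin{proof}
For the direct implication, apply \eqref{angle} to a point close to $z$ in the given direction. Conversely, let $z$ be the projection of $y$. The function $d(\cdot,Q)$ is convex on $[z,y]$, vanishes at $z$, and has initial slope $\ge\sin\theta$.
\end{proof}

For convex subcomplexes of a piecewise spherical CAT(1) complex, $\angle(P,Q)\ge\theta$ will refer to their Euclidean cones. Lemma \ref{locangle} applies to these cones as well. It shows that the condition passes to links at points of $P\cap Q$.

\begin{lem}\label{dihedral}
Let $s,t$ be isometries of a complete piecewise Euclidean CAT(0) complex with $s^2=t^2=(st)^m=1$, where $m\ge2$. Then $\angle(\Fix\,s,\Fix\,t)\ge\pi/m$.
\end{lem}

\begin{proof}
Let $y\in\Fix\,s$. Its orbit under $\langle s,t\rangle$ consists of the points $(ts)^jy$, and the circumcenter $c$ of this orbit is fixed by $s$ and $t$. Assume $y\ne c$. If $\angle_c(y,ty)<2\pi/m$, then the directions from $c$ to the orbit lie on a short loop of the link, hence in a ball of radius $<\pi/2$. Moving $c$ toward the center of that ball would decrease the circumradius. So $\angle_c(y,ty)\ge2\pi/m$, and $d(y,\Fix\,t)=\frac12d(y,ty)\ge\sin(\pi/m)\,d(y,c)$.
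\end{proof}

The next lemma is what allows us to test only two mirrors at a time. For subspaces of a Hilbert space, the same estimate is due to Kassabov \cite{Kas11}. Multiple indices denote intersections.

\begin{lem}\label{triple}
Let $E_1,E_2,E_3$ be convex subcomplexes of a finite piecewise spherical CAT(1) complex $E$. Suppose that $\angle(E_i,E_j)\ge\theta_{ij}$, where $\theta_{12},\theta_{13},\theta_{23}\le\pi/2$ are the angles of a spherical triangle. Let $a$ be the side of that triangle opposite to $\theta_{23}$. Then $\angle(E_{12},E_{13})\ge a$.
\end{lem}

\begin{proof}
Recall that
\begin{equation}\label{cos}
\cos a=\frac{\cos\theta_{23}+\cos\theta_{12}\cos\theta_{13}}{\sin\theta_{12}\sin\theta_{13}}\,,
\end{equation}
so $a\le\theta_{23}$. By induction on $\dim E$, the condition of Lemma \ref{locangle} holds at every point of the cone over $E_{123}$ other than the apex. Suppose that it fails at the apex. By symmetry, we may assume that some $x_0\in E_{12}$ satisfies $d(x_0,E_{123})\ge\pi/2$ and $d(x_0,E_{13})<a$. Choose such a point minimizing $d(x_0,E_{13})$, and let $x_1\in E_{13}$ be nearest to it.

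The inequality \eqref{angle} for the cones fails at $x_0$, hence at all nearby $x\in E_{12}$. By Lemma \ref{locangle}, each such $x$ projects to the apex of the cone over $E_{123}$, that is, $d(x,E_{123})\ge\pi/2$. So $x_0$ is a local minimum of $d(\cdot,E_{13})$ on $E_{12}$. Therefore the segment $[x_0,x_1]\subseteq E_1$ makes angles $\ge\pi/2$ with $E_{12}$ at $x_0$ and with $E_{13}$ at $x_1$.

Since $d(x_0,E_3)<\theta_{23}$, the hypothesis gives $d(x_0,E_{23})<\pi/2$. Let $q\in E_{23}$ be nearest to $x_0$. As $q\notin E_{123}$, the points $x_0,x_1,q$ are distinct. The sides of their triangle lie in $E_1,E_2,E_3$. By Lemma \ref{locangle}, its angles at $x_0,x_1,q$ are at least $\theta_{12},\theta_{13},\theta_{23}$. The same is true of its spherical comparison triangle, in which we now work.

If the angle at $x_0$ is obtuse, slide $q$ toward $x_1$ until that angle is right. If the angle at $x_1$ is then obtuse, slide $q$ toward $x_0$ until that angle is right. Neither move decreases the angle at $q$. This follows from the exterior angle theorem, which applies because the moving point stays within $\pi/2$ of $x_0$ during the first move, and of $x_1$ during the second. The angles at $x_0$ and $x_1$ now lie in $[\theta_{12},\pi/2]$ and $[\theta_{13},\pi/2]$. Comparing the cosine law for this triangle with \eqref{cos} gives $d(x_0,x_1)\ge a$, a contradiction.
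\end{proof}

For $E=\emptyset$ the following is Moussong's lemma \cite{Mou88}. The rotation of arcs in its proof is taken from the arguments of Gromov and Moussong (see \cite[Appendix I]{Dav08}).

\begin{prop}\label{flag}
Let $L$ be a finite metric flag complex, and let $E$ be a finite piecewise spherical CAT(1) complex. For each vertex $s$ of $L$, let $E_s$ be a convex subcomplex of $E$. Suppose that $\angle(E_s,E_t)\ge\pi-\ell_{st}$ for each edge $st$ of $L$, of length $\ell_{st}$. For a simplex $\lambda$ of $L$, set $E_\lambda=\bigcap_{s\in\lambda}E_s$. Then the subcomplex
\[
N=E\cup\bigcup_\lambda\lambda*E_\lambda
\]
of the join $L*E$ is CAT(1) for its intrinsic metric.
\end{prop}

\begin{proof}
We argue by induction on $\dim N$. The link of a vertex $x\in E$ is obtained by the same construction from $\Lk(x,E)$ and the full subcomplex of $L$ on $\{s\mid x\in E_s\}$. The link of a vertex $s\in L$ is obtained from $\Lk(s,L)$, the complex $E_s$, and the subcomplexes $E_{st}$. These data satisfy the hypothesis by Lemma \ref{triple}, applied to the polar triangles of the $2$-simplices containing $s$. So $N$ is locally CAT(1).

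Suppose that $N$ is not CAT(1). By Lemma \ref{loops} and compactness, there are non-shrinkable short loops of minimal length, and each of them is a closed local geodesic. Choose one, $\gamma$, that passes through as many vertices of $L$ as possible.

Let $s$ be a vertex of $L$. In a cell containing $s$, the face opposite to $s$ is at distance $\ge\pi/2$. So the open ball $O_s$ of radius $\pi/2$ around $s$ is an open spherical cone over $\Lk(s,N)$, and it contains no other vertex of $L$. These balls cover $N\setminus E$, because a nonzero nonnegative combination of the vertices of a simplex has positive inner product with one of them.

Suppose that $\gamma$ meets $O_s$. The cone from $s$ over an arc of $\gamma$ in $O_s\setminus\{s\}$ develops into a hemisphere, and the arc develops into a great circle. Hence each component of $\gamma\cap O_s$ has length $\pi$, and there is only one component. If it missed $s$, we could rotate it about its endpoints, within this cone, until it passed through $s$. This preserves the length of $\gamma$ and contradicts its choice. So $\gamma\cap O_s$ consists of two radial segments.

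Let $[s,p]$ be one of these segments, and suppose that $p\notin E$. Then $p\in O_t$ for some $t\ne s$, and near $p$ the segment is radial for both $s$ and $t$. So $\gamma$ follows the edge $st$. Thus $\gamma$ is made of edges of $L$, paths in $E$, and segments of length $\pi/2$ that join a vertex $s$ to $E_s$.

The loop $\gamma$ does not lie in $E$, which is CAT(1). If it lay in $L$, it would be a triangle with sides $\ge\pi/2$ and perimeter $<2\pi$. Such a triangle has a positive definite cosine matrix, so it bounds a simplex and is not a local geodesic. Hence $\gamma$ consists of one path in $E$ and one excursion from $x_0\in E$ to $x_1\in E$, and this excursion contains at most one edge of $L$.

Suppose that the excursion is $x_0,s,x_1$. Then $x_0$ and $x_1$ are at distance $\ge\pi$ in $\Lk(s,N)\supseteq E_s$. By convexity of $E_s$, they are at distance $\ge\pi$ in $E$, and $\gamma$ is not short.

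Suppose that the excursion is $x_0,s,t,x_1$. Then the directions of $x_0$ and $t$ are at distance $\ge\pi$ in $\Lk(s,N)\supseteq E_s\cup(t*E_{st})$. So $d(x_0,E_{st})\ge\pi/2$, and the hypothesis gives $d_E(x_0,x_1)\ge\pi-\ell_{st}$. The length of $\gamma$ is then at least $\pi/2+\ell_{st}+\pi/2+(\pi-\ell_{st})=2\pi$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $A=A[\Gamma]$ and $W=W[\Gamma]$.

\emph{$(1)\Rightarrow(2)$.} The projection $A\to W$ has a set-theoretic section given by reduced words. Both maps send each coset of a standard parabolic subgroup into a coset of the same type. They induce $1$-Lipschitz maps $\U(W,Z)\to\U(A,Z)\to\U(W,Z)$ whose composition is the identity. So the geodesic space $\U(W,Z)$ embeds isometrically in a CAT(0) space.

\emph{$(2)\Rightarrow(3)$.} The projection $\U(W,Z)\to Z$ is a $1$-Lipschitz retraction. So $Z$ is convex in $\U(W,Z)$, and so is $Z_s=Z\cap\Fix\,s$. Every word representing $s$ contains the letter $s$. Hence, for $p\in Z$, every piecewise linear path from $p$ to $sp$ projects to a path that meets $Z_s$. It follows that the midpoint of $[p,sp]$ is the projection of $p$ onto $Z_s$.

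Let $c\in\Fix\,s$, and let $p$ be the point of $Z$ nearest to $c$. The midpoint of $[p,sp]$ lies in $Z$ and is no farther from $c$ than $p$ is. So it equals $p$, and $p\in Z_s$. The nearest point projection onto $Z$ therefore maps $\Fix\,s\cap\Fix\,t$ into $Z_s\cap Z_t$. Now (3) follows from Lemma \ref{dihedral}.

\emph{$(3)\Rightarrow(1)$.} We push the mirrors off $Z$ by inserting small blocks. For $X\subseteq S$ put $Z_X=\bigcap_{s\in X}Z_s$, with $Z_\emptyset=Z$. For $\varepsilon>0$, let $\varepsilon B_X$ be the block $B_X$ scaled by $\varepsilon$, and set
\[
Z^\varepsilon=\bigcup_{X\text{ spherical}}\varepsilon B_X\times Z_X\ \subseteq\ \varepsilon K\times Z\,,\qquad Z^\varepsilon_s=Z^\varepsilon\cap(\varepsilon K_s\times Z)\,.
\]
The development $Y_\varepsilon=\U(A,Z^\varepsilon)$ has finitely many isometry types of cells. We show that it is CAT(0).

Let $z$ be a vertex of $Z$. Apply Proposition \ref{flag} to the nerve $L$ of $\Gamma_{S(z)}$, with $E=\Lk(z,Z)$ and $E_s=\Lk(z,Z_s)$. Its hypothesis follows from (3), since $\ell_{st}=\pi-\pi/m_{s,t}$. We obtain a CAT(1) complex $N_z$. By Subsection \ref{sub22}, the link of the vertex $(v_X,z)$ in $Y_\varepsilon$ is
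\[
\Delta_X*\Lk(\lambda_X,N_z)\,,
\]
which is to be read as $N_z$ if $X=\emptyset$. By Theorem \ref{sph}, this link is CAT(1).

Contracting the blocks to $v_\emptyset$ shows that $Z^\varepsilon$ deformation retracts onto $Z$, so it is simply connected. Similarly, $Z^\varepsilon_s$ deformation retracts onto $\{v_{\{s\}}\}\times Z_s$, so it is connected. Hence every loop in $Y_\varepsilon$ is homotopic to one that follows a closed path of the Cayley graph of $A$, passing from $gZ^\varepsilon$ to $g\sigma_s^{\pm1}Z^\varepsilon$ through $gZ^\varepsilon_s$. Its homotopy class does not depend on the crossing points. For the defining relation between $\sigma_s$ and $\sigma_t$, all crossings can be made at a single point of $\{v_{\{s,t\}}\}\times(Z_s\cap Z_t)$, so the corresponding loop is trivial. Thus $Y_\varepsilon$ is simply connected, and therefore CAT(0).

Let $d_\varepsilon$ and $d$ be the pseudometrics induced on $A\times Z$ by its maps to $Y_\varepsilon$ (through $\{v_\emptyset\}\times Z$) and to $\U(A,Z)$. Forgetting the blocks gives $d\le d_\varepsilon$. Conversely, a piecewise linear path in $\U(A,Z)$ consists of finitely many paths in translates of $Z$, separated by finitely many changes from $g$ to $g\sigma_s^{\pm1}$ at points of $Z_s$. In $Y_\varepsilon$, each change is realized by a path of length $2\varepsilon$. So $d_\varepsilon\to d$ pointwise as $\varepsilon\to0$. The CAT(0) four-point condition passes to this limit. Since $\U(A,Z)$ is a complete geodesic space, it is CAT(0) by \cite[II.1.11]{BH99}.
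\end{proof}

\section{Virtual Artin groups}\label{sec5}

Write $W=W[\Gamma]$, and let $\Sigma=\U(W,K)$ be the Davis complex, which is CAT(0) by \cite{Mou88}. For $\beta\in\Phi$, put $\Sigma_\beta=\Fix\,r_\beta$. The reflection $r_\beta$ fixes the point $[w,x]$ if and only if $\beta\in w\Phi_{S(x)}$. So the $\Sigma_\beta$ make $\Sigma$ a mirrored complex for $\hat\Gamma$.

\begin{proof}[Proof of Theorem \ref{virt}]
Let $k,k'\in A[\hat\Gamma]$ and $w,w'\in W$. By Theorem \ref{BPT}, we have $(kw)^{-1}k'w'\in\VA[\Gamma]_X$ if and only if $w^{-1}w'\in W_X$ and $k^{-1}k'\in A[\hat\Gamma]_{w\Phi_X}$. Hence $[kw,x]\mapsto[k,[w,x]]$ is a cellular isometry
\[
\U(\VA[\Gamma],K)\longrightarrow\U(A[\hat\Gamma],\Sigma)\,.
\]
The mirrors $\Sigma_\beta$ are convex, being fixed sets of isometries. If $m=\hat m_{\beta,\gamma}$ is finite, then $(r_\beta r_\gamma)^m=1$, so $\angle(\Sigma_\beta,\Sigma_\gamma)\ge\pi/m$ by Lemma \ref{dihedral}. We conclude by Theorem \ref{main}.
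\end{proof}

For a Coxeter graph $\Lambda$, let $\Sal[\Lambda]$ be the universal cover of its Salvetti complex (see \cite{Par14}). It has a cell $(k,X)$ of dimension $|X|$ for each $k\in A[\Lambda]$ and each spherical $X$. The faces of $(k,X)$ are the cells $(k\tilde u,Y)$, where $Y\subseteq X$, the element $u\in W[\Lambda_X]$ is shortest in $uW[\Lambda_Y]$, and $\tilde u$ is its lift by a reduced word. The group $A[\Lambda]\rtimes{\rm Aut}(\Lambda)$ acts on $\Sal[\Lambda]$.

\begin{lem}\label{salvetti}
The fixed set of a finite subgroup $F$ of $A[\Lambda]\rtimes{\rm Aut}(\Lambda)$ in $\Sal[\Lambda]$ is contractible. Here $\Lambda$ may be infinite.
\end{lem}

\begin{proof}
Suppose first that $\Lambda$ is of spherical type. Then $F$ preserves the prefix order on $A[\Lambda]$, which is a lattice order, so $F$ fixes the meet of an orbit. After conjugating, we may assume that $F\subseteq{\rm Aut}(\Lambda)$. By \cite{Mic99,Cri00}, $A[\Lambda]^F$ is the Artin group of the finite Coxeter group $W[\Lambda]^F$, whose standard generators are the longest elements of the $F$-orbits of vertices. This identification respects lifts by reduced words and shortest coset representatives. So the $F$-invariant cells form the face poset of the complex $\Sal$ of that Artin group. It is contractible by Deligne's theorem \cite{Del72}.

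Suppose next that $\Lambda$ is finite. Its Deligne complex is the realization of the poset of cosets $kA[\Lambda]_X$ with $X$ spherical, and it is CAT(0) by Theorem \ref{main}. So the poset of $F$-invariant cosets is contractible. Map the poset of $F$-invariant cells to it by $(k,X)\mapsto kA[\Lambda]_X$. The preimage of the set of cosets contained in a given one is contractible by the first case. Quillen's fiber lemma shows that this map is a homotopy equivalence.

Finally, if $\Lambda$ is infinite, then $\Sal[\Lambda]$ is a directed union of $F$-invariant subcomplexes $\Sal[\Lambda_X]$ with $X$ finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Let $X\subseteq\Phi$ be spherical for $\hat\Gamma$. The reflections $r_\beta$, $\beta\in X$, generate a finite group, so $\Sigma_X=\bigcap_{\beta\in X}\Sigma_\beta$ is nonempty and convex. The Gram matrix of $X$ is positive definite, so its roots are linearly independent. The complex $\Sigma$ is a union of Coxeter polytopes of dimension $\le d$. If $\Sigma_X$ meets the interior of one of them, then the $r_\beta$ act on that polytope as reflections in independent roots. Thus $\dim\Sigma_X\le d-|X|$. Set
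\[
\mathcal E=\bigcup_{(k,X)}(k,X)\times\Sigma_X\ \subseteq\ \Sal[\hat\Gamma]\times\Sigma\,.
\]
This complex has dimension $\le d$. It is invariant under the diagonal action of $\VA[\Gamma]=A[\hat\Gamma]\rtimes W$, where $A[\hat\Gamma]$ acts trivially on $\Sigma$. The action is proper, because $A[\hat\Gamma]$ acts freely on the first factor and $W$ acts properly on the second. It is cocompact, because $W$ acts cocompactly on $\Sigma$ and each cell of $\Sigma$ lies in finitely many mirrors.

Let $F$ be a finite subgroup of $\VA[\Gamma]$. Project the poset of $F$-invariant cells of $\mathcal E$ to that of $\Sal[\hat\Gamma]$. The preimage of the set of cells containing an invariant cell $(k,X)$ deformation retracts onto the poset of $F$-invariant cells of $\Sigma_X$. The latter is contractible, since $(\Sigma_X)^F$ is nonempty and convex. By Quillen's fiber lemma and Lemma \ref{salvetti}, $\mathcal E^F$ is contractible. So the barycentric subdivision of $\mathcal E$ is a cocompact classifying space for proper actions.

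The group $A[\hat\Gamma]$ acts freely on $\mathcal E$, hence is torsion free. The preimage in $\VA[\Gamma]$ of a torsion free subgroup of finite index of $W$ is therefore torsion free, and its cohomological dimension is at most $\dim\mathcal E\le d$. On the other hand, $\VA[\Gamma]$ contains an Artin group of spherical type on $d$ generators, which has cohomological dimension $d$. So all these dimensions are equal to $d$.
\end{proof}

\end{document}
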